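# The endpoint Hölder estimate for the complex Monge–Ampère equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that solutions of the complex Monge–Ampère equation with $L^p$ density on a compact Kähler manifold of dimension $n\ge2$ are Hölder continuous with the endpoint exponent $2/(nq)$, where $1<p<\infty$ and $1/p+1/q=1$. No better uniform modulus of continuity exists. We obtain the same endpoint, up to the boundary, for the Dirichlet problem. On compact Hermitian manifolds, and on the ample locus of a big class, we raise the known range of exponents from $\alpha<2/(nq+1)$ to $\alpha<2/(nq)$. The proof starts from the envelope and contact set argument of Di Nezza, Guedj and Lu.

## 1. Introduction

Throughout, $n\ge 2$, $1<p\le\infty$, $1/p+1/q=1$, and
$$a=\frac{2}{nq}.$$
Thus $a<1$ unless $(n,p)=(2,\infty)$. Manifolds are connected. On a compact Kähler manifold $(X,\omega)$ of dimension $n$, consider
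$$(\omega+dd^cu)^n=f\omega^n,\qquad 0\le f\in L^p. \tag{1.1}$$
Kołodziej proved that $u$ is continuous, with oscillation controlled by $\|f\|_p$ [Ko98], and then that it is Hölder continuous [Ko08]. We determine the exact uniform modulus of continuity.

### Previous results

* Examples of Pliś [Pl] and Guedj–Kołodziej–Zeriahi [GKZ] show that the exponent cannot exceed $a$.
* Demailly, Dinew, Guedj, Pham, Kołodziej and Zeriahi [DDGPKZ] obtained every exponent below $2/(nq+1)$, for (1.1) and on the ample locus of a big class.
* The recent preprint [H26] uses the twisted Kähler–Ricci flow to show that $a$ is the *supremum* of the exponents for which a uniform estimate holds in (1.1). To my knowledge this is the best result on Kähler manifolds, and it was not known whether the supremum is attained.
* On Hermitian manifolds the known range is $\alpha<2/(nq+1)$. This is due to Lu–Phung–Tô [LPT], and to Dang [Da] for big forms.
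* For the Dirichlet problem, [GKZ] obtained $\alpha<2/(nq+1)$ under additional hypotheses near the boundary. General $L^p$ densities are treated, with smaller exponents, in [Ch], [BKPZ] and [HZ].

### New results

**Theorem A.** *Assume $a<1$. Let $(X,\omega)$ be compact Kähler and let $u$ be a continuous $\omega$-psh solution of (1.1). Then*
$$|u(x)-u(y)|\le C\,d(x,y)^{2/(nq)},$$
*where $C$ depends only on $X,\omega,p$ and an upper bound for $\|f\|_p$. If $p=\infty$ and $n\ge3$, the same holds on every compact Hermitian manifold, with $C$ also depending on $\operatorname{osc}u$.*

**Theorem B.** *Let $\Omega\Subset\mathbb C^n$ be a smooth strictly pseudoconvex domain. Let $0<\sigma<1$, $\varphi\in C^{2\sigma}(\partial\Omega)$ and $0\le f\in L^p(\Omega)$. The continuous psh solution of*
$$(dd^cu)^n=f\,(dd^c|z|^2)^n,\qquad u|_{\partial\Omega}=\varphi,$$
*belongs to $C^{\min(\sigma,a)}(\overline\Omega)$. Its norm is bounded in terms of $\Omega,p,\sigma,\|\varphi\|_{C^{2\sigma}}$ and $\|f\|_p$.*

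Here $C^{2\sigma}$ means $C^{0,2\sigma}$ if $2\sigma\le1$, and $C^{1,2\sigma-1}$ otherwise.

**Theorem C.** *Let $(X,\omega)$ be compact Hermitian and let $\theta$ be a smooth real $(1,1)$-form, not necessarily closed. Suppose that $\theta+dd^c\chi_0\ge\varepsilon_0\omega$, where $\varepsilon_0>0$ and $\chi_0$ has analytic singularities along a possibly empty set $Z$ and is smooth elsewhere. Let $u$ be $\theta$-psh with minimal singularities. Assume that on $X\setminus Z$ it is continuous and satisfies $(\theta+dd^cu)^n\le f\omega^n$, with $f\in L^p(X)$. Then $u\in C^\alpha_{\rm loc}(X\setminus Z)$ for every $\alpha<a$.*

Minimal singularities means that each $\theta$-psh function on $X$ is at most $u$ plus a constant. The case $\theta=\omega$, $Z=\emptyset$ is the Hermitian equation. For a big class on a Kähler manifold, $X\setminus Z$ can be taken to be the ample locus, and the solution satisfies the hypotheses (see Theorem D of [DDGPKZ] and the discussion preceding it).

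**Theorem D.** *On every compact Kähler manifold there are $\kappa>0$ and solutions $u_r$ of (1.1), for all small $r>0$, with densities bounded in $L^p$ and $u_r(y_r)-u_r(x_r)\ge\kappa r^a$ at points with $d(x_r,y_r)=O(r)$. The same holds in a ball with zero boundary values.*

So the modulus $t^a$ in Theorem A cannot be replaced by any $o(t^a)$. I do not settle the endpoint in the remaining cases of Theorem C, including Lipschitz regularity for $(n,p)=(2,\infty)$.

### Method

To prove their Moser–Trudinger inequality, Di Nezza, Guedj and Lu [DGL, Theorem 2.1] take the envelope of a non-plurisubharmonic function built from the potential. The Monge–Ampère measure of the envelope lives on the contact set, where it is controlled by the measure of the potential. This idea was developed further in [GL].

We apply it to $u-V$, where $V$ regularizes $u$ at a scale $\rho$ on which $u$ oscillates by about $c$. We arrange that all eigenvalues of $\omega+dd^cV$ are at least $c$, and that their sum is at least $c/\rho^2$ where contact can occur. Then $f\gtrsim c^n/\rho^2$ on the contact set, so this set is small. It must also carry enough mass to produce an envelope of depth $c$. Comparing these two facts gives every exponent below $a$.

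For the endpoint we integrate the contact inequality and add auxiliary Monge–Ampère equations in dimension $n-1$, posed on the coordinate projections of level sets. The use of auxiliary equations with De Giorgi iteration is in the spirit of [GPT]. The construction of $V$ uses the Kiselman–Legendre transform, as in [De] and [DDGPKZ], together with Richberg's method of gluing by maxima.

## 2. Standard facts

We write $dd^c=i\partial\bar\partial$ and $\theta_v=\theta+dd^cv$. In $\mathbb C^k$ we put $\beta=dd^c|z|^2$ and $|S|=\int_S\beta^k$. The ball of radius $R$ about $0$ is $B_R$, and $B=B_1$.

Products of positive currents $\theta_i+dd^cv_i$, with $\theta_i$ smooth and $v_i$ continuous, are defined locally by expansion into Bedford–Taylor products. They are positive, multilinear and continuous under locally uniform convergence. The $\theta_i$ need not be closed [BT82, KN].

**(F1) Comparison principle** [BT76, BT82]. If $v_1,v_2$ are continuous and psh on an open subset of $\mathbb C^n$, and $G=\{v_1<v_2\}$ is relatively compact in it, then $\int_G(dd^cv_2)^n\le\int_G(dd^cv_1)^n$. On a bounded domain, $(dd^cv_1)^n\le(dd^cv_2)^n$ and $v_1\ge v_2$ on the boundary imply $v_1\ge v_2$.

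**(F2) Kołodziej's estimate** [Ko96, Ko98]. On a smooth strictly pseudoconvex domain in $\mathbb C^k$, the equation $(dd^cv)^k=F\beta^k$ with $0\le F\in L^s$, $s>1$, and continuous boundary data has a unique continuous psh solution. For zero boundary data, $\|v\|_\infty^k\le C_s\|F\|_s$. For $k=1$ this is classical.

By (F1) and Hölder's inequality, a continuous psh function $v$ with zero boundary values and $(dd^cv)^n\le \mathbf 1_Sf\beta^n$ therefore satisfies
$$\|v\|_\infty^n\le C_\nu\|f\|_p|S|^\nu\qquad(0<\nu<1/q). \tag{2.1}$$

**(F3) Envelopes** ([Wa], [DGL, Lemma 4.1]). Let $H\le0$ be continuous with compact support in $B$. Its largest psh minorant $P(H)$ is continuous on $\overline B$ and vanishes on $\partial B$. The measure $(dd^cP(H))^n$ is carried by $\{P(H)=H\}$.

**(F4) Contact inequality** (cf. [DGL, Lemma 4.2]). If $v_1\le v_2$ are continuous and $\theta$-psh, then $\mathbf 1_{\{v_1=v_2\}}\theta_{v_1}^n\le\theta_{v_2}^n$. Indeed, $\max(v_1+\varepsilon,v_2)$ equals $v_1+\varepsilon$ near the contact set and tends uniformly to $v_2$.

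**(F5) Kiselman's minimum principle** [Ki]. If $\Phi(z,\zeta)$ is psh on $G\times\{0<|\zeta|<r\}$ and depends on $\zeta$ only through $|\zeta|$, then $\inf_\zeta\Phi$ is psh or identically $-\infty$ on the domain $G$.

## 3. Two local estimates

In this section $\theta$ is a smooth real $(1,1)$-form on $B\subset\mathbb C^n$.

A *configuration of height $c>0$* consists of an open set $E\Subset B$ and functions $u,V\in C(\overline E)$ that are $\theta$-psh in $E$, such that:

* $\theta_u^n\le f\beta^n$ and $\theta_V\ge c\beta$ in $E$;
* $h=(V-u)/c$ is positive in $E$, vanishes on $\partial E$, and has maximum $1$.

We extend $h$ by zero to $\mathbb C^n$. The configuration has *width $\rho\in(0,1]$* if also
$$\theta_V\wedge\beta^{n-1}\ge c\rho^{-2}\beta^n\quad\text{in }E. \tag{3.1}$$
In that case
$$\theta_V^n\ge c^{n-1}\theta_V\wedge\beta^{n-1}\ge c^n\rho^{-2}\beta^n. \tag{3.2}$$

**Proposition 3.1.** *Let $0<\nu<1/q$. A configuration of height $c$ satisfies*
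$$c^n\le C_\nu\|f\|_p|E|^\nu.$$
*If it has width $\rho$, then $c^n\le C_\nu\|f\|_p\,\rho^{2\nu}$. If moreover $p=\infty$, then $c^n\le\|f\|_\infty\rho^2$.*

*Proof.* Let $e=P(-h)$ and $\mathcal C=\{x\in B:e(x)=-h(x)\}$. Since $\min e\le-1$, the maximum principle gives $e<0$ in $B$. Hence $\mathcal C\subset E$.

In $E$ we have $V+ce\le u$, with equality on $\mathcal C$. By (F4),
$$\mathbf 1_{\mathcal C}\big(\theta_V^n+c^n(dd^ce)^n\big)\le \mathbf 1_{\mathcal C}(\theta_V+c\,dd^ce)^n\le\mathbf 1_{\mathcal C}f\beta^n. \tag{3.3}$$
By (F3), $(dd^c(ce))^n\le\mathbf 1_{\mathcal C}f\beta^n$ on all of $B$. So (2.1) gives
$$c^n\le C_\nu\|f\|_p|\mathcal C|^\nu. \tag{3.4}$$
This proves the first claim and shows that $|\mathcal C|>0$.

If the width is $\rho$, then (3.2) and (3.3) give $f\ge c^n\rho^{-2}$ almost everywhere on $\mathcal C$. Therefore
$$c^n\rho^{-2}|\mathcal C|^{1/p}\le\|f\|_p. \tag{3.5}$$
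For $p=\infty$ this is the last claim. For the second claim, use (3.4) if $|\mathcal C|\le\rho^2$ and (3.5) otherwise. ∎

The next proposition removes the loss in the exponent.

**Proposition 3.2.** *Let $\theta$ be closed and $p<\infty$. Suppose that a configuration of height $c$ and width $\rho$ satisfies*
$$|h(x)-h(y)|\le\Gamma\,(|x-y|/\rho)^b\qquad(x,y\in\mathbb C^n), \tag{3.6}$$
*where $\Gamma\ge1$ and $0<b_0\le b\le1$. Then $c^n\le C\|f\|_p\,\rho^{2/q}$, with $C=C(n,p,b_0,\Gamma)$.*

*Proof.* For $0<t<1$ put
$$E_t=\{h>t\},\qquad m(t)=\rho^{-2}|E_t|>0,\qquad \Xi=c^{-n}\|f\|_p\,\rho^{2/q}.$$
We must bound $\Xi$ from below.

Let $\psi$ be continuous and psh near $\overline B$, with $-\tau\le\psi\le0$. The set $G=\{x\in E:u<V+c\psi-ct\}$ satisfies $E_{t+\tau}\subset G\subset E_t\Subset E$. Since $\theta$ has a potential on $B$, (F1) gives
$$\int_{E_{t+\tau}}(\theta_V+c\,dd^c\psi)^n\le\int_{E_t}f\beta^n\le c^n\,\Xi\,m(t)^{1/q}. \tag{3.7}$$
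Taking $\psi=0$, $\tau=0$ and using (3.2), we get $m(t)\le\Xi\,m(t)^{1/q}$, that is,
$$m(t)\le\Xi^p. \tag{3.8}$$

Now let $\tau>0$ and $t+\tau<1$. Let $\pi_j:\mathbb C^n\to\mathbb C^{n-1}$ omit the $j$-th coordinate, and let $S_j$ be the open set $\pi_j(E_{t+\tau})$. By (3.6), the ball of radius $\rho(\tau/\Gamma)^{1/b}$ about any point of $E_{t+\tau}$ lies in $E_t$. Each fibre of $E_t$ over $S_j$ thus contains a disc of that radius. By Fubini's theorem,
$$|S_j|\le C\tau^{-2/b_0}m(t).$$

Fix $1<s<p$, and let $\beta'$ be the Euclidean form of $\mathbb C^{n-1}$. By (F2), there are continuous psh functions $v_j$ on the ball of radius $2$ in $\mathbb C^{n-1}$ with
$$(dd^cv_j)^{n-1}=\mathbf 1_{S_j}\beta'^{\,n-1},\qquad -\Theta\le v_j\le0,\qquad \Theta^{n-1}=C\big(\tau^{-2/b_0}m(t)\big)^{1/s}.$$
Put $\kappa=\tau/(n\Theta)$ and $\psi=\kappa\sum_jv_j\circ\pi_j$. Then $-\tau\le\psi\le0$.

On the open set $E_{t+\tau}$, the current $(dd^c(v_j\circ\pi_j))^{n-1}$ is the constant form $\pi_j^*\beta'^{\,n-1}$. These $n$ forms add up to $\beta^{n-1}$. Expanding, dropping positive terms and using (3.1), we find on $E_{t+\tau}$
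$$(\theta_V+c\,dd^c\psi)^n\ge(c\kappa)^{n-1}\theta_V\wedge\beta^{n-1}\ge c^n\kappa^{n-1}\rho^{-2}\beta^n.$$
So (3.7) yields $\kappa^{n-1}m(t+\tau)\le\Xi\,m(t)^{1/q}$. Equivalently,
$$m(t+\tau)\le C\,\Xi\,\tau^{-k}m(t)^{1+\nu},\qquad \nu=\frac1s-\frac1p>0,\quad k=n-1+\frac2{b_0s}.$$

Put $m_i=m(3/4-2^{-i-1})$ for $i\ge0$. Then $m_{i+1}\le C'\Xi\,2^{ki}m_i^{1+\nu}$. Suppose that $\Xi\le1$ and $C'\Xi\le2^{-k/\nu}$. By (3.8) and induction, $m_i\le2^{-ki/\nu}$ for all $i$. This forces $m(3/4)=0$, a contradiction. ∎

## 4. Constructing a configuration

### 4.1. A common setting

In both cases below, $(X,\omega)$ is compact Hermitian and $\Omega\subset X$ is open. On $\Omega$, the function $u$ is continuous and $\theta$-psh with $\theta_u^n\le f\omega^n$. We choose a smooth function $\chi$ and a weight $\ell\ge1$ on $\Omega$ such that
$$\theta_\chi\ge\omega,\qquad g:=u-\chi\ \text{ satisfies }\ C^{-1}\ell\le g\le C\ell,\qquad \sup u-u\le C\ell. \tag{4.1}$$

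**Global case (Theorems A and C).** Let $\Omega=X\setminus Z$ and $\ell=1+\log^+(1/d(\cdot,Z))$, with $\ell=1$ if $Z=\emptyset$. In Theorem A take $\theta=\omega$ and $\chi=\inf u-1$.

In Theorem C, rescale $\omega$ so that $\varepsilon_0=2$, and take $\chi=(1+\varepsilon)\chi_0-C$ with $\varepsilon$ small and $C$ large. Then (4.1) follows from $\chi_0-O(1)\le u\le O(1)$ and Łojasiewicz's inequality.

**Dirichlet case (Theorem B).** Place $\Omega$ in a large flat torus $X$. Take $\theta=0$, $\omega=\beta$, $\ell=1$ and $\chi=|z|^2-C$.

Put $\gamma=a$ in the global case and $\gamma=\min(\sigma,a)$ in the Dirichlet case.

**Lemma 4.1.** *In the Dirichlet case, $|u(x)-u(\xi)|\le C_\partial|x-\xi|^\gamma$ for $x\in\overline\Omega$ and $\xi\in\partial\Omega$. The constant depends only on the data in Theorem B.*

*Proof.* Let $v$ be the solution with density $0$ and boundary values $\varphi$. By Bedford–Taylor [BT76], $v\in C^\sigma(\overline\Omega)$ with controlled norm. Let $u^0$ be the solution with density $f$ and boundary values $0$. By (F1), $v+u^0\le u\le v$. It suffices to estimate $u^0$.

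Let $\varrho$ be a smooth strictly psh defining function of $\Omega$. For small constants $\varepsilon_1,\varepsilon_2>0$ independent of $\xi$, the function
$$\phi=\varepsilon_1(\varrho-\varepsilon_2|z-\xi|^2)$$
is psh and takes values in $(-1,0)$ on $\Omega$. It satisfies $|\phi(x)|\le C|x-\xi|$. The set $\{\phi>-t\}$ lies within $Ct$ of $\partial\Omega$ and within $C\sqrt t$ of $\xi$, so its volume is at most $Ct^{n+1/2}$.

For $k\ge0$, let $u_k$ be the solution with zero boundary values and density $f\mathbf 1_{\{2^{-k-1}\le-\phi<2^{-k}\}}$. Since $n+\frac12>2$, the number $\nu=n\gamma/(n+\frac12)$ is less than $1/q$. By (2.1), $\|u_k\|_\infty\le C2^{-k\gamma}$.

We also have $u_k\ge2^{k+1}\|u_k\|_\infty\phi$. This is clear where $\phi\le-2^{-k-1}$. On the rest of $\Omega$ it follows from (F1), because $(dd^cu_k)^n=0$ there.

By (F1) again, $u^0\ge\sum_ku_k$. Since $0<\gamma<1$,
$$|u^0|\le C\sum_k2^{-k\gamma}\min(1,2^{k+1}|\phi|)\le C|\phi|^\gamma.\qquad∎$$

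### 4.2. The transform

Fix finitely many charts $z_j$ onto $B_3$, each extending past the closure, such that the sets $\{|z_j|<1\}$ cover $X$. Write $\beta_j=dd^c|z_j|^2$, and let $B_j(x,t)$ be the closed coordinate ball. Fix $L\ge2$ such that $\beta_j$ and $\omega$ agree up to a factor $L$, as do the coordinate distance and $d$. Put $A=1+\log L$.

Below, $C_0$ and then $K_0$ are large constants depending only on $X,\omega,\theta$ and the charts. Call $(r,c,K)$ *admissible* if
$$K\ge K_0,\qquad 0<C_0r\le c\le\frac1{4K}.$$
A large $K_0$ makes $r$ and $c$ as small as the charts require. We take $C_0$ so large that $\theta\le C_0\beta_j$, and that translates in each chart satisfy
$$\theta+dd^c\big(u(\cdot+\xi)\big)\ge-C_0|\xi|\,\omega. \tag{4.2}$$

Let $\Omega'=\Omega$ in the global case, and $\Omega'=\{x\in\Omega:d(x,\partial\Omega)>2Lr\}$ in the Dirichlet case. For $x\in\Omega'$ with $|z_j(x)|<2$, define
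$$M_j(x,t)=\max_{B_j(x,t)}u+C_0t,\qquad U_j(x)=\inf_{0<t\le r}\Big(M_j(x,t)+c\log\frac rt\Big),$$
and put $w_j=(U_j-u)/c\ge0$.

**Lemma 4.2.** *The function $U_j$ is continuous and $\theta_{U_j}\ge-c\omega$. On overlaps, $|w_j-w_k|\le2\log L$.*

*Proof.* Work in the chart. Let $|\xi|\le1$ and $0<|\zeta|<2r$. View $\theta(z)$ as a Hermitian form. For $(Y,\tau)\in\mathbb C^n\times\mathbb C$, the Cauchy–Schwarz inequality gives
$$\theta(z+\zeta\xi)[Y+\tau\xi]\le\theta(z)[Y]+C|\zeta||Y|^2+C|\tau|^2/|\zeta|.$$
Given $z_0$ and $\varepsilon>0$, choose a quadratic polynomial $Q$ with
$$\theta+C_0r\omega\le dd^cQ\le\theta+(C_0r+\varepsilon)\omega\quad\text{near }z_0.$$
Since $\partial_\zeta\partial_{\bar\zeta}|\zeta|=1/(4|\zeta|)$, the function $u(z+\zeta\xi)+C_0|\zeta|+Q(z)$ is psh in $(z,\zeta)$ when $C_0$ is large. Its supremum over $\xi$ is $M_j(z,|\zeta|)+Q(z)$, which is upper semicontinuous and hence psh. By (F5), $U_j+Q$ is psh near $z_0$. Letting $\varepsilon\to0$ gives $\theta_{U_j}\ge-C_0r\omega\ge-c\omega$.

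The function $M_j$ is convex in $\log t$, hence continuous in $t$. Inclusions between nearby balls then show that it is jointly continuous. Since $M_j\ge u$, the infimum can locally be restricted to a compact interval of $t$. So $U_j$ is continuous.

Finally, $B_k(x,t/L^2)\subset B_j(x,t)$ gives $M_k(x,t/L^2)\le M_j(x,t)$. Hence $w_k\le w_j+2\log L$. ∎

On $\Omega'$ define
$$F_j=\tfrac12w_j-A(1+|z_j|^2)-Kg,\qquad F=\max_{j:\,|z_j|<2}F_j,\qquad D=\{F>0\}.$$
If $|z_j(x)|^2\ge3$ and $|z_k(x)|<1$, then $F_j(x)<F_k(x)-2$. Consequently:

> $(*)$ An index with $|z_j|^2\ge3$ never realizes the maximum, even if each $F_j$ is changed by at most $1$.

So $F$ is locally the maximum of a fixed family of continuous functions.

If $x\in D$, then $w_k(x)>2A$ for some $k$, so $w_j(x)>2$ for every $j$. Taking $t=r$ in the definition of $U_j$ gives
$$\max_{B_j(x,r)}u-u(x)>c\qquad(x\in D,\ |z_j(x)|<2). \tag{4.3}$$

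We shall perturb $F_j$ to
$$\widetilde F_j=F_j+\lambda(\tilde u_j-u)/c,$$
where $0\le\lambda\le\frac14$ and the continuous functions $\tilde u_j$ satisfy
$$\lambda|\tilde u_j-u|\le c,\qquad T_j:=\theta_{\tilde u_j}+C_0c\,\omega\ge0. \tag{4.4}$$
The trivial choice $\lambda=0$, $\tilde u_j=u$ is allowed. We have
$$u+c\widetilde F_j=\tfrac12U_j+\lambda\tilde u_j+Kc\chi+(\tfrac12-\lambda-Kc)u-Ac(1+|z_j|^2). \tag{4.5}$$
The first four terms form a convex combination. If $K_0\ge1+C_0+AL+3L$, it follows that
$$\theta+dd^c(u+c\widetilde F_j)\ge3Lc\,\omega+\lambda T_j. \tag{4.6}$$

### 4.3. Localization

Suppose that $\overline D\subset\Omega'$ and $\sup F\ge4$, and that the $\tilde u_j$ are given on $\overline D\cap\{|z_j|<2\}$. By $(*)$, the function $\widetilde F=\max_j\widetilde F_j$ is continuous on $\overline D$. It is at most $1$ on $\partial D$. Its maximum is at least $3$, and so is attained at some $x_0\in D$.

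Choose $k$ with $|z_k(x_0)|<1$, and use the coordinate $z=z_k-z_k(x_0)$. Put
$$h=\widetilde F-\widetilde F(x_0)+1-2|z|^2,\qquad E=\{x\in D\cap B:h(x)>0\},\qquad V=u+ch.$$
We have $h\le-1$ on $\partial(D\cap B)$, so $E\Subset D\cap B$. Also $\max h=h(x_0)=1$. By (4.6), $V$ is locally a maximum of functions $V_j$ with
$$\theta_{V_j}\ge c\beta+\lambda T_j. \tag{4.7}$$
Thus $(E,u,V)$ is a configuration of height $c$, with density $L^nf$.

### 4.4. The width

Fix a smooth radial mollifier $\eta\ge0$ supported in $B$ and positive on $\overline B_{1/2}$. Write $\eta_t=t^{-2n}\eta(\cdot/t)$. The next lemma is a quantitative Liouville theorem.

**Lemma 4.3.** *Let $I\subset(0,1)$ be a compact interval. There are $N_1,N_2$, depending only on $n$ and $I$, with the following property. Let $b\in I$, $\Lambda\ge2$ and $R=\Lambda^{N_1}$. Suppose that $v$ is subharmonic on $B_R$, has $b$-Hölder seminorm at most $\Lambda$, and satisfies $\max_{\overline B}v\ge v(0)+1$. Then $\Delta(v*\eta_R)(0)\ge\Lambda^{-N_2}$.*

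*Proof.* Write $v_t=v*\eta_t$. For large $N_1$ we have $|\nabla v_{R/2}|\le C\Lambda R^{b-1}\le\frac14$ on $\overline B$. Since $v_{R/2}\ge v$, it follows that $v_{R/2}(0)\ge v(0)+\frac34$. For $\tau=(4\Lambda)^{-1/b}$ we have $v_\tau(0)\le v(0)+\frac14$.

By Newton's theorem, $\eta_{R/2}-\eta_\tau=\Delta G$, where $G$ is supported in $\overline B_{R/2}$ and $G\le C\tau^{2-2n}$. Hence
$$\tfrac12\le\int G\,\Delta v\le C\tau^{2-2n}\,\Delta v(\overline B_{R/2})\le C\tau^{2-2n}R^{2n}\,\Delta v_R(0).\qquad∎$$

**Proposition 4.4.** *Let $I\subset(0,1)$ be a compact interval. There is $N$, depending only on $I,X,\omega,\theta$ and the charts, with the following property. Let $(r,c,K)$ be admissible, $b\in I$, $\Lambda\ge2$ and $\rho=\Lambda^Nr$. Assume that $\rho\le c$ and $\sup F\ge4$. Assume also that the $\rho$-neighbourhood of $D$ lies in $\Omega$, and that on this neighbourhood*
$$|u(x)-u(y)|\le\Lambda c\,(d(x,y)/r)^b. \tag{4.8}$$

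1. *For every $0<\alpha<a$ we have $c\le C_\alpha\|f\|_p^{1/n}\rho^\alpha$.*
2. *In the settings of Theorems A and B, with $K=K_0$, we have $c\le C_\Lambda\|f\|_p^{1/n}\rho^a$.*

*The constants do not depend on $r$, $c$ or $b\in I$, and $C_\alpha$ does not depend on $\Lambda$ or $K$.*

*Proof.* Since $\Lambda\ge2$, fixed constants can be absorbed into powers of $\Lambda$. The exponents $N_3,\dots,N_6$ below do not depend on $N$, which is chosen last. We require $\rho\ge4Lr$, so that $\overline D\subset\Omega'$.

Let $x\in D$ with $|z_j(x)|<2$. In the chart $z_j$, consider the psh function
$$v(\zeta)=c^{-1}\big(u(x+r\zeta)+C_0r^2|\zeta|^2\big).$$
It is defined on $B_R$ whenever $R\ge 1$ and $2LRr\le\rho$. By (4.8) and $(Rr)^2\le c$, its $b$-Hölder seminorm there is at most $C\Lambda$. By (4.3), $\max_{\overline B}v\ge v(0)+1$.

Lemma 4.3 therefore gives $R=\Lambda^{N_3}$, independent of $x$ and $j$, such that $\tilde u_j=u*\eta_{Rr}$ satisfies
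$$\Delta\tilde u_j(x)\ge\Lambda^{-N_4}c\,r^{-2}-C.$$
By (4.8), $|\tilde u_j-u|\le C\Lambda R^bc$. By (4.2) and $Rr\le c$, we have $T_j\ge0$. So (4.4) holds with $\lambda=\Lambda^{-N_5}\le\frac14$.

Form the configuration of §4.3. Since $cr^{-2}\ge\Lambda^{2N}$, the additive constant in the last display is negligible for large $N$. The traces of the nonnegative form $T_j$ in different charts are comparable. Thus, for $N$ large,
$$\lambda T_j\wedge\beta^{n-1}\ge\Lambda^{-N_6}c\,r^{-2}\beta^n\ge c\rho^{-2}\beta^n.$$
By (4.7), each $V_j$ satisfies (3.1). That inequality bounds the Euclidean Laplacian from below by a fixed smooth function, so it passes to maxima. The configuration therefore has width $\rho$. Proposition 3.1 gives assertion 1, and also assertion 2 when $p=\infty$.

In the remaining cases of assertion 2, $\theta$ is closed and $\chi$ is Lipschitz. By Proposition 3.2, it suffices to check (3.6) with $\Gamma=\Gamma(\Lambda)$.

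The operations $u\mapsto U_j$ and $u\mapsto\tilde u_j$ are monotone, and commute with translations and with adding constants. Hence $U_j$ and $\tilde u_j$ satisfy (4.8) on $\overline D\cap\{|z_j|<2\}$, up to a fixed factor.

Let $x,y\in\overline E$ with $|x-y|\le r$, and let $j$ realize $\widetilde F(x)$. By $(*)$, $|z_j(x)|^2<3$, so $|z_j(y)|<2$. Then
$$\widetilde F(x)-\widetilde F(y)\le\widetilde F_j(x)-\widetilde F_j(y)\le C\Lambda(|x-y|/r)^b.$$
By symmetry, $|h(x)-h(y)|\le C\Lambda(|x-y|/r)^b$. This bound is trivial for $|x-y|\ge r$, because $0\le h\le1$ on $\overline E$. It survives extension by zero, because $h=0$ on $\partial E$. So (3.6) holds with $\Gamma=C\Lambda^{N+1}$. ∎

**Remark 4.5.** In the Dirichlet case, suppose that $\rho\ge4Lr$ and $2C_\partial(3\rho)^\gamma<c$. By Lemma 4.1, $|u(y)-u(x)|<c$ whenever $d(x,\partial\Omega)\le2\rho$ and $d(x,y)\le\rho$. By (4.3), no such $x$ lies in $D$. So the $\rho$-neighbourhood of $D$ lies in $\Omega$.

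## 5. Exponents below the endpoint

For $0<b<\gamma$, let $H(b)$ be the statement that there is $C_b$ with
$$u(y)-u(x)\le e^{C_b\ell(x)}d(x,y)^b$$
for all $x\in\Omega$ and all $y$ in the domain of $u$. In this section, constants may depend on $u$.

**Proposition 5.1.** *In both cases of §4.1, $H(b)$ holds for all $0<b<\gamma$.*

This contains Theorem C.

*Proof.* **Step 1: a criterion.** Suppose that for some fixed $K$, with $c=r^b$, we have $F\le4$ for all $r\le r_1$. We claim that $H(b)$ holds.

Let $x\in\Omega'$ and $|z_k(x)|<1$. Then $w_k(x)<C_1\ell(x)$ for a constant $C_1$. So there is $t\le r$ with
$$\log(r/t)\le C_1\ell(x),\qquad M_k(x,t)-u(x)\le C_1\ell(x)r^b.$$
Given $x\in\Omega$ and $y\ne x$, take $r=Le^{C_1\ell(x)}d(x,y)$. There are three possibilities.

* If $r\le r_1$ and $x\in\Omega'$, then $y\in B_k(x,t)$. Hence $u(y)-u(x)\le C_1\ell(x)r^b$.
* If $r>r_1$, a bound of the same form follows from (4.1).
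* If $x\notin\Omega'$, we are in the Dirichlet case, and it follows from Lemma 4.1.

This gives $H(b)$.

**Step 2: $H(b_0)$ holds for some $b_0>0$.** In the Dirichlet case, the solution is known to be Hölder continuous on $\overline\Omega$ with some exponent [BKPZ, HZ].

In the global case we need the weighted statement, so we prove it. By (4.5) and (4.6) with $\lambda=0$, the function $u+cF$ built with $K=K_0$ is $\theta$-psh and bounded above on $\Omega$. It extends across $Z$. Since $u$ has minimal singularities, this $F$ is bounded above.

Now take $K=K_0+1$. Then $F\to-\infty$ at $Z$, so $\overline D\subset\Omega$. If $\sup F\ge4$, then §4.3 with $\lambda=0$ and Proposition 3.1 give $c^n\le C|E|^\nu$, for a fixed $\nu\in(0,1/q)$.

To bound $|E|$, let $v=u+C_0|z_k|^2-C\le0$, a psh function on $B_3$. Let $\bar v(x)$ be its mean over the ball of radius $\sqrt r$ about $x\in B_2$. The submean inequality on balls of radius $\sqrt r+r$ gives
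$$\max_{B_k(x,r)}v\le(1+\sqrt r)^{-2n}\,\bar v(x).$$
Since $\nabla v\in L^1_{\rm loc}$, we have $\|\bar v-v\|_{L^1(B_2)}\le C\sqrt r$. Integrating (4.3) over $E$ now gives $c|E|\le C\sqrt r$.

Hence $c^{n+\nu}\le Cr^{\nu/2}$. This is false for $c=r^{b_0}$ if $b_0$, and then $r$, are small. So $F\le4$, and Step 1 applies.

**Step 3: raising the exponent.** Fix $b_0<\gamma'<\gamma''<\gamma$, decreasing $b_0$ if necessary. Let $N$ correspond to $I=[b_0,\gamma']$. Choose $\varepsilon>0$ with
$$\gamma'+\varepsilon<(1-3N\varepsilon)\gamma''. \tag{5.1}$$
We show that $H(b)$ implies $H(b+\varepsilon)$ for every $b\in I$. Finitely many applications give $H(\gamma')$, which proves the proposition.

Put $c=r^{b+\varepsilon}$. By $H(b)$, there is $C'\ge\max(1,C_b)$ with $M_j(x,t)-u(x)\le e^{C'\ell(x)}t^b$. Choosing $t\le r$ so that the right side equals $c$, we get
$$w_j\le1+\frac{\varepsilon\log(1/r)+C'\ell}{b}.$$
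Fix $K\ge K_0$ with $Kg\ge C'\ell/b$. The triple $(r,c,K)$ is admissible for small $r$. The definition of $F$ gives
$$C'\ell\le\varepsilon\log(1/r)\quad\text{on }D.$$

In particular, $D$ is at distance at least $r^\varepsilon$ from $Z$ when $Z\neq\emptyset$. At points of $\Omega$ within $r^\varepsilon/2$ of $D$, we therefore have $e^{C_b\ell}\le r^{-2\varepsilon}$. On that set, (4.8) holds with $\Lambda=r^{-3\varepsilon}$.

Now $\rho=r^{1-3N\varepsilon}$, and (5.1) gives
$$\rho^{\gamma''}=o(c)\qquad(r\to0). \tag{5.2}$$
For small $r$ we thus have $\rho\le c\le r^\varepsilon/2$, and Remark 4.5 applies in the Dirichlet case. If $\sup F\ge4$, Proposition 4.4(1) gives $c\le C\rho^{\gamma''}$, contradicting (5.2). So $F\le4$ for small $r$, and Step 1 gives $H(b+\varepsilon)$. ∎

## 6. The endpoint: proof of Theorems A and B

Here $\gamma<1$, and $\sup g$ and $\operatorname{osc}u$ are bounded in terms of the stated data. Put $I=[\gamma/2,\gamma]$ and let $\gamma/2\le\alpha<\gamma$. By Proposition 5.1, the seminorm
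$$S=\sup_{x\ne y\in\Omega}\frac{|u(x)-u(y)|}{d(x,y)^\alpha}$$
is finite. We bound $S$ in terms of the data, independently of $\alpha$. Letting $\alpha\uparrow\gamma$ then proves both theorems.

We may assume that $S$ is large. Choose $x\ne y$ such that, with $\delta=d(x,y)$,
$$u(y)-u(x)\ge\tfrac12S\delta^\alpha.$$
Then $S\delta^\alpha\le2\operatorname{osc}u$, so $\delta$ is small, uniformly in $\alpha$.

Let $K=K_0$ and $Y=2(4+2A+K_0\sup g)$. Fix $\kappa>0$, depending only on the data, with $2\kappa Y\le1$ and $8K_0\kappa\operatorname{osc}u\le1$. Set
$$c=\kappa S\delta^\alpha,\qquad r=Le^Y\delta,\qquad\Lambda=Le^Y/\kappa,\qquad\rho=\Lambda^Nr.$$
Then $c\le1/(4K_0)$, and (4.8) holds on all of $\Omega$ with $b=\alpha$. Moreover,
$$\rho^\gamma/c\le C\delta^{\gamma-\alpha}/S\le C/S.$$
So for large $S$ the triple is admissible and $\rho\le c$. In the Dirichlet case Remark 4.5 applies. It also shows that $x\in\Omega'$, since $u(y)-u(x)\ge Yc>c$.

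Choose $k$ with $|z_k(x)|<1$. If $L\delta\le t\le r$, then $y\in B_k(x,t)$, so $M_k(x,t)-u(x)\ge Yc$. If $t\le L\delta$, then $\log(r/t)\ge Y$. Thus $w_k(x)\ge Y$, and
$$F(x)\ge Y/2-2A-K_0\sup g=4.$$

Proposition 4.4(2) now gives
$$\kappa S\delta^\alpha=c\le C\rho^a\le C'\delta^a.$$
Since $\alpha<a$ and $\delta\le1$, we conclude that $S\le C'/\kappa$. ∎

## 7. Sharpness: proof of Theorem D

Fix $b=a/2$ and $M>12/a$. Put $b'=b+4/M$, so that $b'<a$. For small $r$, define on $B$
$$t=1-|z|^2,\qquad J=r^2t^{-M},\qquad Q=|z_1|^2+J,\qquad v=r^{a-b}Q^{b/2}.$$
The function $\log J$ is psh, so $\log Q$ and $v$ are psh.

Let $\tau=r^{2/M}$. Let $\vartheta$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. On $B_3$ put
$$W_r=\vartheta(t/\tau)\,v+(3\tau-t)_+^2\in C^{1,1}.$$

On the shell $\{\tau\le t\le3\tau\}$, the function $Q$ is comparable to $1$. There the first term of $W_r$ has $C^2$ norm $O(r^{a-b}\tau^{-2})=o(\tau)$. The second term is psh, with complex Hessian at least $2\tau\beta$ where $t\le2\tau$. Hence $W_r$ is psh and uniformly bounded, and its second derivatives are uniformly bounded on $\{t\le3\tau\}$.

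On $\{t\ge3\tau\}$ we have $W_r=v$ and $r^2\le J\le1$. Also
$$0\le dd^cv\le Cr^{a-b}Q^{b/2-1}\big(i\,dz_1\wedge d\bar z_1+Jt^{-2}\beta\big).$$
Using $t^{-1}=(J/r^2)^{1/M}$ and $J\le Q$, we obtain
$$\frac{(dd^cv)^n}{\beta^n}\le Cr^{n(a-b)}Q^{nb/2-n}J^{n-1}t^{-2n}\le Cr^{n(a-b')}(|z_1|^2+r^2)^{nb'/2-1}.$$
Since $nb'<2/q$, the $L^p(B)$ norm of the right side is at most $Cr^{na-2+2/p}=C$. On the other hand,
$$W_r(r,0,\dots,0)-W_r(0)\ge(2^{b/2}-1)\,r^a.$$
As $W_r$ is constant on $\partial B_2$, this proves the statement for a ball.

Now let $X$ be compact Kähler. Cutting off a small multiple of $\log|z|$ gives an $\omega$-psh function $G$ with one logarithmic pole, smooth elsewhere. Rescale the coordinates at the pole and add a constant to $G$. We may then assume that on $B_3$
$$G=\varepsilon_1\log(|z|/2),\qquad\omega=dd^c\phi,\qquad|\phi|\le\varepsilon_1/10,\qquad\phi=O(|z|^2).$$
Choose $\varepsilon_2>0$, independent of $r$, with $|\varepsilon_2W_r|\le\varepsilon_1/10$.

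Let $u_r$ be a regularized maximum of $\varepsilon_2W_r-\phi$ and $G$, with a fixed small parameter. It equals the first function on $B_{3/2}$ and equals $G$ near $\partial B_3$. Extend it by $G$ to $X$. Then $u_r$ is $\omega$-psh, with uniformly bounded second derivatives outside $B_{3/2}$. Its densities are therefore bounded in $L^p$, and
$$u_r(r,0,\dots,0)-u_r(0)\ge\varepsilon_2(2^{b/2}-1)r^a-O(r^2).\qquad∎$$

The exponent $\sigma$ in Theorem B is also optimal, as is well known. In the unit ball, the function $-(1-\operatorname{Re}z_1)^\sigma$ has density $0$ and boundary values in $C^{2\sigma}$.
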